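\documentclass[12pt,reqno,a4paper]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CW}{\mathcal{W}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
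\DeclareMathOperator{\bias}{bias}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Random Artin--Schreier curves of large genus]{Irreducibility of zeta functions of random Artin--Schreier curves of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a finite field $\F_q$ of characteristic $p$, and let $n$ tend to infinity through the powers of $p$. Consider the curve $y^p-y=h(x)/Q(x)$ of genus $(p-1)(n-1)$, where $Q\in\F_q[x]$ is a random monic irreducible polynomial of degree $n$ and $h$ is a random nonzero polynomial of smaller degree. We prove that, with probability tending to $1$, the numerator of its zeta function is irreducible and its Jacobian is absolutely simple. This establishes, for these families, the large genus analogue of Chavdarov's generic irreducibility theorem. It holds over every finite field, and for $p=2$ the curves are hyperelliptic.

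A Newton polygon reduces the problem to excluding finitely many Frobenius eigenvalues. To exclude them, we prove a Littlewood--Offord theorem for $p$-adic functions on $\F_p$-vector spaces: such a function rarely vanishes as soon as a single one of its nonlinear Taylor terms has small bias. We verify this hypothesis by computing the term of order $p$ with the Cartier operator.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The zeta function of a curve of genus $g$ over $\F_q$ is determined by an integer polynomial of degree $2g$, the characteristic polynomial of Frobenius on the Jacobian. A decomposition of the Jacobian up to isogeny produces a factorisation of this polynomial. One expects that a typical member of a natural family of curves admits no such factorisation.

There are two ways to make this precise. In the \emph{large field limit}, the genus is fixed and $q\to\infty$. Here Chavdarov \cite{Chavdarov} proved, as conjectured by Katz, that almost all members of a family with large monodromy have an irreducible Frobenius polynomial; see also Chai and Oort \cite{CO}. Kowalski's large sieve \cite{Kowalski} makes this quantitative and lets $g$ grow slowly with $q$. These arguments rest on the equidistribution of Frobenius in finite symplectic groups. They do not apply when $q$ is small, since those groups are then much larger than the family.

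This paper concerns the \emph{large genus limit}, in which $q$ is fixed and $g\to\infty$. We work with the following curves.

\begin{definition}[The family]\label{def:family}
Let $q$ be a power of a prime $p$, and let $\CP(n)$ be the set of monic irreducible polynomials of degree $n\ge2$ in $\F_q[x]$. For $Q\in\CP(n)$, put
\[
V_Q\coloneqq\{h/Q : h\in\F_q[x],\ \deg h<n\}.
\]
For nonzero $f\in V_Q$, let $C_f$ be the smooth projective curve with affine equation $y^p-y=f(x)$, and let $J_f$ be its Jacobian.
\end{definition}

The curve $C_f$ is an ordinary Artin--Schreier curve of genus $(p-1)(n-1)$. When $p=2$ we obtain, up to quadratic twist, all ordinary hyperelliptic curves whose Weierstrass points form one Galois orbit. The zeros of the zeta functions of ordinary Artin--Schreier curves have been studied in the large genus limit by Bucur, David, Feigon and Lal\'in \cite{BDFL} and by Entin and Pirani \cite{EP}. Our first result is about their arithmetic.

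\begin{introtheorem}\label{thm:simple}
Fix a power $q$ of a prime $p$. Sample $Q\in\CP(n)$ and then $f\in V_Q\setminus\{0\}$ uniformly at random. Then
\[
\PP\big(J_f\textup{ is absolutely simple}\big)\to1
\]
as $n\to\infty$ through the powers of $p$.
\end{introtheorem}

The rest of this section compares Theorem~\ref{thm:simple} with earlier work and states two further results. The argument is outlined in \S\ref{sec:overview}, where it is broken into propositions. We deduce the results on curves from these in \S\ref{sec:deduction}, and supply the remaining proofs in \S\S\ref{sec:first-order}--\ref{sec:degenerate}.

Rather little is known about the decomposition of Jacobians over a fixed finite field. Howe and Zhu \cite{HZ} constructed absolutely simple abelian varieties of every dimension over every finite field, and raised the corresponding existence question for Jacobians. The dimension of the largest simple factor of a Jacobian tends to infinity with the genus; this result of Serre was made effective by Elkies, Howe and Ritzenthaler \cite{EHR}. Excluding even one prescribed factor for almost all members of a family is already a substantial problem. For hyperelliptic curves in odd characteristic and the Frobenius eigenvalue $\sqrt q$, it is the density version of Chowla's nonvanishing conjecture. Li \cite{Li} showed that this eigenvalue occurs infinitely often, Ellenberg, Li and Shusterman \cite{ELS} bounded its frequency for large $q$, and results for fixed $q$ are very recent \cite{KPS,Chowla}.

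Sometimes a congruence settles the matter. The zeta function of a cyclic cover of the line of prime degree is determined, modulo that prime, by the branch locus; see \cite{CDFKSW} for the hyperelliptic case. For instance, if $p=2$ and $n$ is a prime with $2$ as a primitive root, then this congruence shows that every $J_f$ is simple. In the situation of Theorem~\ref{thm:simple} the congruence excludes nothing, because the numerator of the zeta function is a power of $1-T$ modulo $p$. We know of no earlier density-one irreducibility theorem over a fixed field for a family in which irreducibility is not forced in this way.

Theorem~\ref{thm:simple} follows from a stronger statement, in which $Q$ is held fixed. For $j\ge1$, let $P_{f,j}\in\Z[X]$ be the characteristic polynomial of the $j$-th power of the Frobenius of $J_f$.

\begin{introtheorem}\label{thm:master}
Fix a power $q$ of a prime $p$. For every power $n\ge p^2$ of $p$ there is an explicit set $\CP^*(n)\subset\CP(n)$ such that the following hold:
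\begin{enumerate}
\item (few exceptions) $\#\CP^*(n)/\#\CP(n)=1-O\big(nq^{-n/(2p^2)}\big)$;
\item (irreducibility) uniformly for $Q\in\CP^*(n)$, as $n\to\infty$ we have
\[
\PP_{f\in V_Q\setminus\{0\}}\big(P_{f,j}\textup{ is irreducible over $\Q$ for all }j\ge1\big)\to1.
\]
\end{enumerate}
\end{introtheorem}

The degrees $n$ are chosen so that a Newton polygon provides one very large irreducible factor. This idea comes from the work of Bary-Soroker, Hokken, Kozma and Poonen \cite{BHKP} on Littlewood polynomials of special degrees. For polynomials with independent coefficients, a fixed small factor can then be excluded with the classical Littlewood--Offord inequality. The coefficients of a zeta function are far from independent, and our main task is to find a substitute for that inequality.

To state it, let $\zeta$ be a primitive $p$-th root of unity, and put $\CO\coloneqq\Z_p[\zeta]$ and $\varpi\coloneqq\zeta-1$. For a function $F$ on an $\F_p$-vector space $V$ and $w\in V$, write $\Delta_wF(f)\coloneqq F(f+w)-F(f)$.

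\begin{definition}[Admissible functions]\label{def:admissible}
Let $V$ be a finite $\F_p$-vector space. A function $F\colon V\to\CO$ is \emph{admissible} if $\Delta_{w_1}\cdots\Delta_{w_s}F$ takes values in $\varpi^s\CO$ for all $s\ge1$ and all $w_1,\dots,w_s\in V$. Its \emph{$s$-th symbol} is
\[
\Phi_s(w_1,\dots,w_s)\coloneqq\varpi^{-s}\Delta_{w_1}\cdots\Delta_{w_s}F(f)\bmod\varpi\ \in\F_p.
\]
\end{definition}

The condition for $s+1$ shows that $\Phi_s$ does not depend on $f$ and is multilinear. Every $\CO$-linear combination of characters of $V$ is admissible. The \emph{bias} of a multilinear form $\Phi$ with values in $\F_p$ is
\[
\bias(\Phi)\coloneqq\EE\,\psi\big(\Phi(w_1,\dots,w_s)\big),\qquad\psi(a)\coloneqq\exp(2\pi ia/p),
\]
where the $w_i$ are independent and uniform.

\begin{introtheorem}\label{thm:LO}
Fix a prime $p$, an integer $d\ge2$ and a real number $\delta>0$. There is $\beta=\beta(p,d,\delta)>0$ with the following property. If $F\colon V\to\CO$ is admissible and its $d$-th symbol has bias at most $\beta$, then
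\[
\PP_{f\in V}\big(F(f)=0\big)\le\delta.
\]
\end{introtheorem}

The assumption $d\ge2$ is necessary, as the function $\zeta^{\ell(f)}-1$ with $\ell$ a nonzero linear form shows. Iterated differences in families of twists are familiar from Smith's work on Selmer groups \cite{Smith}, where each successive $p$-adic layer is analysed arithmetically. The point of Theorem~\ref{thm:LO} is that information about one layer suffices. Its proof develops a Ramsey-theoretic argument of Alon and Beigel \cite{AB}.

\begin{remark}
We expect Theorem~\ref{thm:simple} to hold as $n\to\infty$ through all integers, but we do not prove this. For general $n$ the $L$-function has several large $p$-adic factors, and our method only excludes rational factors of bounded degree. Because of the use of Ramsey's theorem, we also obtain no useful rate of convergence.
\end{remark}

\subsection*{Notation}
Throughout, $q=p^k$ is fixed and implied constants may depend on it. The integer $n\ge p^2$ is a power of $p$, and $Q\in\CP(n)$. We fix a root $\xi\in\F_{q^n}$ of $Q$ and put $\xi_j\coloneqq\xi^{q^j}$ for $j\in\Z/n\Z$. The letter $m$ always runs over monic polynomials in $\F_q[x]$ coprime to $Q$. We fix an embedding $\overline\Q\subset\overline\Q_p$ and normalise the valuation by $v(\varpi)=1$. A \emph{Weil $q$-number} is an algebraic integer all of whose complex conjugates have absolute value $\sqrt q$. Finally, $[R]\coloneqq\{1,\dots,R\}$.

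\section{Overview and proof strategy}\label{sec:overview}

\subsection*{Preliminaries}
For $f\in V_Q$, set
\[
f[m]\coloneqq\sum_{m(\alpha)=0}f(\alpha)\in\F_q,\qquad\langle f,m\rangle\coloneqq\Tr_{\F_q/\F_p}f[m],
\]
where roots are counted with multiplicity. Define power series $\Lambda$ and $L$ by
\begin{equation}\label{eq:L}
\Lambda(f,T)=(1-T)L(f,T)=\sum_m\zeta^{\langle f,m\rangle}T^{\deg m}.
\end{equation}
In particular, $\Lambda(0,T)=(1-T^n)/(1-qT)$. For $f\ne0$, the series $L(f,T)$ is the Artin--Schreier $L$-function of $f$; the factor $1-T$ accounts for the point at infinity, where $f$ vanishes. We use the following classical facts, which go back to Weil; see \cite{Bombieri}.

\begin{lemma}\label{lem:Weil}
Let $f\in V_Q$ be nonzero. Then $L(f,T)\in\Z[\zeta][T]$ has degree $2n-2$, and its inverse roots are Weil $q$-numbers. The eigenvalues of Frobenius on $J_f$, with multiplicity, are the inverse roots of $\prod_{c\in\F_p^\times}L(cf,T)$.
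\end{lemma}

The polynomials $L(cf,T)$ are the Galois conjugates of $L(f,T)$. We prove Theorem~\ref{thm:master} by expanding \eqref{eq:L} in powers of $\varpi$. The term of order $1$ yields a large irreducible factor, and the term of order $p$ is used to exclude the small ones.

\subsection*{A large irreducible factor}
Since $\zeta^a\equiv1+a\varpi\bmod\varpi^2$, we have
\begin{equation}\label{eq:first-order}
\Lambda(f,T)\equiv\Lambda(0,T)+\varpi D_f(T)\bmod\varpi^2,\qquad D_f(T)\coloneqq\sum_m\langle f,m\rangle T^{\deg m}.
\end{equation}
We shall see that $D_f\in\F_p[T]$ is a polynomial. Let $b(f)\in\Z_{\ge0}\cup\{\infty\}$ be the order of vanishing of its derivative $D_f'$ at $T=1$.

\begin{proposition}[The first-order term]\label{prop:first-order}
Let $M$ be a power of $p$ with $p\le M\le n$. For every $Q\in\CP(n)$,
\[
\PP_{f\in V_Q}\big(b(f)\ge M\big)\le8/M.
\]
\end{proposition}

Let $\CW(M)$ be the set of $t\in\overline\Q$ such that $v(t-1)>0$ and $1/t$ is a Weil $q$-number of degree at most $2pM$. This set is finite and does not depend on $n$.

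\begin{proposition}[Reduction to finitely many eigenvalues]\label{prop:Newton}
Let $M\ge1$ be an integer, let $n\ge4pM^3$, and let $f\in V_Q$ satisfy $b(f)<M$, so that $f\ne0$.
\begin{enumerate}[label=(\alph*)]
\item If $L(f,T)$ has no zero in $\CW(M)$, then it is irreducible over $\Q(\zeta)$.
\item If $L(f,T)$ is irreducible over $\Q(\zeta)$, then $P_{f,j}$ is irreducible over $\Q$ for all $j\ge1$.
\end{enumerate}
\end{proposition}

These two propositions are proved in \S\ref{sec:first-order} and \S\ref{sec:Newton}.

\subsection*{Small factors}
It remains to bound the probability that $L(f,t)=0$ for a fixed $t$. By \eqref{eq:L}, the coefficient of $T^j$ in $L(f,T)$ is $A_j(f)\coloneqq\sum_{\deg m\le j}\zeta^{\langle f,m\rangle}$. This is an admissible function of $f$, with $s$-th symbol $\sum_{\deg m\le j}\prod_i\langle f_i,m\rangle$. Moreover $A_j(f)\to0$ in $\CO$ as $j\to\infty$, for every $f$ including $f=0$. So, for each $s$, these symbols vanish for large $j$, and we may define a multilinear form on $V_Q$ by
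\begin{equation}\label{eq:Theta}
\Theta_Q(f_1,\dots,f_p)\coloneqq\sum_{j\ge0}\Big(\sum_{\deg m\le j}\ \prod_{i=1}^p\langle f_i,m\rangle\Big)\in\F_p.
\end{equation}

\begin{lemma}\label{lem:admissible}
Let $t\in\overline\Q_p$ satisfy $v(t-1)>0$. There is an admissible function $F\colon V_Q\to\CO$ with $p$-th symbol $\Theta_Q$ such that $F(f)=0$ whenever $L(f,t)=0$.
\end{lemma}

\begin{proof}
The ring $\CO[t]$ has an $\CO$-basis $1,t-1,\dots,(t-1)^{r-1}$. Let $\vartheta\colon\CO[t]\to\CO$ be the coordinate of $1$. The minimal polynomial of $t-1$ is congruent to $X^r$ modulo $\varpi$, so $\vartheta(t^j)\equiv1\bmod\varpi$ for all $j\ge0$. Hence $F(f)\coloneqq\vartheta(L(f,t))=\sum_j\vartheta(t^j)A_j(f)$ has the required properties.
\end{proof}

To apply Theorem~\ref{thm:LO}, we need $\Theta_Q$ to have small bias. We have no simple formula for this form on all of $V_Q$. On the subspace of functions $g^p/Q$, however, the Cartier operator kills all contributions but one. The remaining one is governed by the element
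\[
\nu\coloneqq\sum_{j=1}^{n-1}\frac{j}{\xi_j-\xi}\in\F_{q^n}.
\]

\begin{definition}[Degenerate denominators]\label{def:degenerate}
We call $Q$ \emph{degenerate} if $\nu=c(\xi)/w(\xi)$ for some $c,w\in\F_q[x]$ of degree less than $n/(4p^2)$, with $w\ne0$. This does not depend on the choice of $\xi$. We let $\CP^*(n)$ be the set of $Q\in\CP(n)$ that are not degenerate.
\end{definition}

\begin{proposition}[Small bias]\label{prop:bias}
As $n\to\infty$, we have $\bias(\Theta_Q)\to0$ uniformly for $Q\in\CP^*(n)$.
\end{proposition}

\begin{proposition}[Few degenerate denominators]\label{prop:degenerate}
The number of degenerate $Q\in\CP(n)$ is $O\big(q^{n-n/(2p^2)}\big)$.
\end{proposition}

After recalling some properties of the bias in \S\ref{sec:bias}, we prove Theorem~\ref{thm:LO} in \S\ref{sec:LO}. Propositions~\ref{prop:bias} and~\ref{prop:degenerate} are proved in \S\ref{sec:Cartier} and \S\ref{sec:degenerate}.

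\section{From the propositions to Theorems~\ref{thm:simple} and~\ref{thm:master}}\label{sec:deduction}

\subsection*{Proof of Theorem~\ref{thm:master}}
Part (1) follows from Proposition~\ref{prop:degenerate}, since $\#\CP(n)\gg q^n/n$.

For part (2), fix $\delta>0$ and a power $M\ge p$ of $p$ with $8/M\le\delta$. Let $Q\in\CP^*(n)$. By Lemma~\ref{lem:admissible}, Proposition~\ref{prop:bias} and Theorem~\ref{thm:LO} with $d=p$, each $t\in\CW(M)$ satisfies
\[
\PP_{f\in V_Q}\big(L(f,t)=0\big)\le\frac{\delta}{1+\#\CW(M)}
\]
once $n$ is large in terms of $q$ and $\delta$. Together with Proposition~\ref{prop:first-order}, this shows that, with probability at least $1-2\delta$, we have $b(f)<M$ and $L(f,T)$ has no zero in $\CW(M)$. Any such $f$ is nonzero, and all the $P_{f,j}$ are irreducible by Proposition~\ref{prop:Newton}. \qed

\subsection*{Proof of Theorem~\ref{thm:simple}}
A nonzero proper abelian subvariety of $J_f$ over $\overline\F_q$ is defined over some $\F_{q^j}$. Its Frobenius polynomial is then a nonconstant proper factor of $P_{f,j}$ in $\Z[X]$. The result therefore follows from the two parts of Theorem~\ref{thm:master}. \qed

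\section{The first-order term}\label{sec:first-order}

In this section we prove Proposition~\ref{prop:first-order}. Taking the residue at $\xi$ identifies $V_Q$ with $\F_{q^n}$: the function with residue $a$ is $f=\sum_{j\in\Z/n\Z}a^{q^j}/(x-\xi_j)$.

\begin{lemma}\label{lem:D}
If $f\in V_Q$ has residue $a$ at $\xi$, then $D_f(T)=\sum_{j=1}^nd_jT^j$, where
\[
d_j=\Tr_{\F_{q^n}/\F_p}\Big(\frac{a}{\xi_j-\xi}\Big)\quad\text{for }0<j<n,\qquad d_n=-\sum_{j=1}^{n-1}d_j.
\]
\end{lemma}

\begin{proof}
The function $m\mapsto f[m]$ is completely additive, and $\sum_mT^{\deg m}=1-T^n$ in $\F_q[[T]]$. Summing over monic irreducible $P\ne Q$, we obtain
\[
\sum_mf[m]T^{\deg m}=(1-T^n)\sum_Pf[P]\sum_{i\ge1}T^{i\deg P}=(1-T^n)\sum_{j\ge1}S_jT^j,
\]
where $S_j$ is the sum of $f(\alpha)$ over all $\alpha\in\F_{q^j}$ with $Q(\alpha)\ne0$. If $n\nmid j$, the logarithmic derivative of $x^{q^j}-x$ gives $\sum_{\alpha\in\F_{q^j}}1/(\alpha-\xi)=1/(\xi_j-\xi)$. Hence $S_j=\Tr_{\F_{q^n}/\F_q}(a/(\xi_j-\xi))$. If $n\mid j$, then $\sum_{\alpha\in\F_{q^j}\setminus\{\xi\}}1/(\alpha-\xi)=0$. Removing the other roots of $Q$ from this sum gives $S_j=-S_1-\dots-S_{n-1}$. So $S_j$ has period $n$, and the lemma follows on taking traces to $\F_p$.
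\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:first-order}]
For $i\in\Z/M\Z$, let $Q_i\coloneqq\prod_{j\equiv i\bmod M}(x-\xi_j)$. These are the irreducible factors of $Q$ over $\F_{q^M}$. For $i\in(\Z/M\Z)^\times$, put
\[
w_i\coloneqq\frac{Q_i'(\xi)}{Q_i(\xi)}=-\sum_{j\equiv i\bmod M}\frac1{\xi_j-\xi}.
\]
Since $(T-1)^M=T^M-1$ in $\F_p[T]$, we have $b(f)\ge M$ exactly when $T^M-1$ divides $\sum_jjd_jT^j$. By Lemma~\ref{lem:D}, this means that $\Tr_{\F_{q^n}/\F_p}(aw_i)=0$ for all units $i$. The probability of this event is the reciprocal of the size of the $\F_p$-span of the $w_i$. So it is at most $1/R$, where $R$ is the number of distinct values of the $w_i$.

Fix a nonzero $c\in\Z/M\Z$, and suppose that $i$ and $i+c$ are units with $w_i=w_{i+c}$. Applying a power of Frobenius, we see that $Q_{-i}$ divides $Q_0'Q_c-Q_0Q_c'$. This polynomial is nonzero, because $Q_0$ and $Q_c$ are coprime, separable and nonconstant. Its degree is less than $2n/M$, so there is at most one such $i$ for each $c$. Counting the diagonal too, there are at most $2M$ ordered pairs of units $(i,i')$ with $w_i=w_{i'}$. As there are at least $M/2$ units, Cauchy--Schwarz gives $(M/2)^2\le2MR$, that is, $R\ge M/8$.
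\end{proof}

\section{The Newton polygon}\label{sec:Newton}

We now prove Proposition~\ref{prop:Newton}, whose hypotheses are in force throughout this section. Put $U\coloneqq1-T$, and regard $\Lambda_f\coloneqq\Lambda(f,T)$ and $D_f$ as polynomials in $U$. We have $1-T^n\equiv U^n\bmod p$, and $p^2$ divides $\binom ni$ for $0<i<n/p$. So \eqref{eq:first-order} gives
\begin{equation}\label{eq:shape}
\Lambda_f=U^n+\varpi\Psi_f(U),\qquad\Psi_f\in\CO[U],\qquad\Psi_f\equiv D_f\bmod(\varpi,U^{n/p}).
\end{equation}
Let $a\coloneqq\ord_{U=0}D_f$ and $N\coloneqq n-a$. Then $a\ge1$ by Lemma~\ref{lem:D}, and $a\le M$ because $b(f)<M$. Our assumption on $n$ implies
\begin{equation}\label{eq:sizes}
M<n/p-1,\qquad M/N<M^{-2},\qquad(n-1)M^{-2}\ge2.
\end{equation}

By \eqref{eq:shape}, the coefficient of $U^i$ in $\Lambda_f$ has valuation at least $2$ for $i<a$, exactly $1$ for $i=a$, exactly $0$ for $i=n$, and at least $1$ otherwise. Thus the segment from $(a,1)$ to $(n,0)$ is an edge of the Newton polygon. Discarding the root $U=0$, we find that the roots $u$ of $L(f,1-U)$ fall into three groups:
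\begin{enumerate}[label=(\roman*)]
\item $N$ roots with $v(u)=1/N$;
\item $a-1$ roots with $v(u)>1/N$;
\item $n-1$ roots with $v(u)<0$.
\end{enumerate}
The roots in (i) are conjugate over $\Q_p(\zeta)$, and each generates a totally ramified extension of degree $N$. The inverse root $1/(1-u)$ is a unit in cases (i) and (ii), and a nonunit in case (iii). Since $D_{cf}=cD_f$, the same description applies to $cf$ for all $c\in\F_p^\times$.

\begin{proof}[Proof of Proposition~\ref{prop:Newton}(a)]
Let $G$ be a factor of $L(f,T)$ over $\Q(\zeta)$ with $G(0)=1$; its coefficients lie in $\Z[\zeta]$. We first show that exactly half of its inverse roots are units.

Let $\overline G$ be the image of $G$ under $\zeta\mapsto\zeta^{-1}$. By Lemma~\ref{lem:Weil}, its inverse roots are the numbers $q/\lambda$, with $\lambda$ running over those of $G$. Apply this first to $L(f,T)$ itself. As $L(-f,T)$ has $n-1$ unit inverse roots, $q/\lambda$ is a unit for each of the $n-1$ nonunit inverse roots $\lambda$ of $L(f,T)$. So the number of nonunit inverse roots of $G$ equals the number of unit inverse roots of $\overline G$. The latter is the degree of $\overline G\bmod\varpi$. Since $\overline G\equiv G\bmod\varpi$, it is also the number of unit inverse roots of $G$, as claimed.

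Now suppose that $L(f,T)$ is reducible. One irreducible factor has all the roots in (i). Any other irreducible factor $G$ has at most $a-1$ unit inverse roots. Hence $\deg G\le2(a-1)$, and $G$ has a zero $t=1-u$ with $u$ in (ii). This zero lies in $\CW(M)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Newton}(b)]
By hypothesis and Lemma~\ref{lem:Weil}, all Frobenius eigenvalues of $J_f$ are conjugate over $\Q$. So each $P_{f,j}$ is a power of an irreducible polynomial, and it suffices to find a simple root. Let $t=1-u$ with $u$ in (i), and suppose that $t^{-j}$ is a multiple root of $P_{f,j}$. Then there are $c\in\F_p^\times$ and a root of unity $\eta$ with $L(cf,\eta t)=0$, where $t$ is a multiple zero of $L(f,T)$ in case $c=1$ and $\eta=1$.

As $\eta t$ is a unit, $1-\eta t$ belongs to group (i) or (ii) for $cf$. Hence $v(\eta-1)>0$, and the order of $\eta$ is a power of $p$. Let $E$ be the maximal tamely ramified extension of $\Q_p(\zeta)$. The degree over $E$ of a root in (i) is the largest power of $p$ dividing $N=n-a$, which is at most $a$. A root in (ii) has degree less than $a$. Thus $[E(\eta):E]\le M^2$. A root of unity of order $p^i>1$ has degree $p^{i-1}$ over $E$, and its difference from $1$ has valuation $p^{1-i}$. Writing $1-\eta t=u+z$, we conclude that
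\[
v(z)\ge M^{-2}.
\]
By \eqref{eq:sizes}, it follows that
\begin{equation}\label{eq:power}
(u+z)^n-u^n=zY,\qquad Y\coloneqq\sum_{i=1}^n\binom niu^{n-i}z^{i-1},\qquad v(Y)\ge2.
\end{equation}
Indeed, the terms with $i<n$ have valuation at least $1+(n-1)/N$, and the last term has valuation at least $(n-1)M^{-2}$.

Suppose first that $c\ne1$. Then
\[
0=\Lambda_{cf}(u+z)-\Lambda_f(u)=zY+\varpi\big(\Psi_{cf}(u+z)-\Psi_{cf}(u)\big)+\varpi\big(\Psi_{cf}(u)-\Psi_f(u)\big).
\]
By \eqref{eq:shape}, the last term has valuation exactly $1+a/N$. The other two have valuation at least $1+M^{-2}$, which contradicts \eqref{eq:sizes}.

Suppose now that $c=1$. The quotient $(\Lambda_f(u+z)-\Lambda_f(u))/z$, read as $\Lambda_f'(u)$ if $z=0$, must vanish. It equals $Y+\varpi\Psi_f'(u)+\varpi zY_1$ for some $Y_1$ with $v(Y_1)\ge0$. By \eqref{eq:shape} and \eqref{eq:sizes}, we have $v(\Psi_f'(u))=b(f)/N<M^{-2}$. So the middle term has strictly the smallest valuation, and this is again a contradiction.
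\end{proof}

\section{Interlude: the bias of a multilinear form}\label{sec:bias}

Let $\Phi\colon V_1\times\dots\times V_d\to\F_p$ be multilinear, where the $V_i$ are finite $\F_p$-vector spaces. Averaging over the last variable gives
\begin{equation}\label{eq:bias}
\bias(\Phi)=\PP\big(\Phi(w_1,\dots,w_{d-1},\cdot\,)=0\big).
\end{equation}
In particular, the bias is unchanged by nonzero scalar multiples. Parts (a)--(c) of the next lemma are due to Lovett \cite{Lovett}; we include the short proofs.

\begin{lemma}\label{lem:bias}
Let $\Phi$ and $\Phi'$ be multilinear forms on $V_1\times\dots\times V_d$.
\begin{enumerate}[label=(\alph*)]
\item If $G-\Phi$ is a sum of multilinear forms in proper subsets of the variables, then $|\EE\,\psi(G)|\le\bias(\Phi)$.
\item The bias of $\Phi$ is at most that of its restriction to any product of subspaces.
\item We have $\bias(\Phi+\Phi')\ge\bias(\Phi)\bias(\Phi')$.
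\item If $\bias(\Phi)\le p^{-R^d}$, then there are $w_{i,j}\in V_i$, for $i\in[d]$ and $j\in[R]$, such that
\begin{equation}\label{eq:pattern}
\Phi(w_{1,j_1},\dots,w_{d,j_d})=\begin{cases}1&\text{if }j_1<\dots<j_d,\\0&\text{otherwise.}\end{cases}
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $G_1$ be the sum of the terms of $G$ that involve $w_1$. The average of $\psi(G_1)$ over $w_1$ is $0$ or $1$, so $|\EE\,\psi(G)|\le\EE\,\psi(G_1)$. Repeating this for $w_2,\dots,w_d$ leaves only $\Phi$.

(b) Apply (a) on each product of cosets of the subspaces.

(c) The right-hand side equals $\EE\,\psi(\Phi(\mathbf w)+\Phi'(\mathbf w+\mathbf w'))$. Fix $\mathbf w'$ and apply (a).

(d) Choose the $w_{i,j}$ independently and uniformly, and let $G$ be a nontrivial linear combination of the $R^d$ values on the left of \eqref{eq:pattern}. Pick a tuple $(j_1,\dots,j_d)$ with nonzero coefficient, and fix all vectors other than $w_{1,j_1},\dots,w_{d,j_d}$. Then (a) gives $|\EE\,\psi(G)|\le\bias(\Phi)$. By Fourier inversion, \eqref{eq:pattern} holds with probability at least $p^{-R^d}\big(1-(p^{R^d}-1)\bias(\Phi)\big)>0$.
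\end{proof}

\section{A Littlewood--Offord theorem}\label{sec:LO}

In this section we prove Theorem~\ref{thm:LO}. The plan is to construct many independent switches, each of which changes $F$ by $\varpi^d$ times a unit, and any $t$ of which interact only at order $\varpi^{dt}$. Admissibility by itself only gives order $\varpi^t$. The faster decay prevents $F$ from returning to a value after a small number of switches.

\subsection*{A Ramsey decomposition}
Let $\Sigma$ be a finite alphabet containing the letter $0$. A function on $\Sigma^s$ is \emph{normalised} if it vanishes whenever one of its arguments is $0$. By inclusion--exclusion, every $G\colon\Sigma^R\to\CO/\varpi^K$ can be written uniquely as
\begin{equation}\label{eq:expansion}
G(x)=\sum_{S\subset[R]}c_S(x|_S)
\end{equation}
with each $c_S$ normalised. The values of $c_S$ are $|S|$-fold differences of $G$. We call $G$ \emph{filtered} if $c_S$ is divisible by $\varpi^{|S|}$ for every $S$. A \emph{subcube} with \emph{free set} $I\subset[R]$ is a subset of $\Sigma^R$ obtained by fixing all letters outside $I$.

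The following lemma adapts the argument of Alon and Beigel \cite{AB}.

\begin{lemma}\label{lem:Ramsey}
Let $R$ be sufficiently large in terms of $p$, $\Sigma$ and two positive integers $K$ and $r$. Let $G\colon\Sigma^R\to\CO/\varpi^K$ be filtered. Then $\Sigma^R$ can be partitioned into subcubes with free sets $I$ of size $r$, on each of which
\begin{equation}\label{eq:homogeneous}
G(x)=c_0+\sum_{s=1}^{K-1}\ \sum_{\substack{j_1<\dots<j_s\\j_1,\dots,j_s\in I_s}}c_s(x_{j_1},\dots,x_{j_s}).
\end{equation}
Here $I\subset I_s\subset[R]$, and $c_s$ is a normalised function on $\Sigma^s$ divisible by $\varpi^s$. All these data may depend on the subcube.
\end{lemma}

\begin{proof}
We construct the terms for $s=K-1,\dots,1$ in turn, starting with $I_K\coloneqq[R]$. Suppose that we are on a subcube with free set $I_{s+1}$, on which $G$ is the sum of the terms of \eqref{eq:homogeneous} with index greater than $s$ and of a remainder. Suppose also that the remainder is a filtered function of the free letters, whose expansion \eqref{eq:expansion} only involves sets with $|S|\le s$. This holds at the start, because $c_S=0$ for $|S|\ge K$.

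Colour each $s$-element set $S\subset I_{s+1}$ by the function $c_S$ of the remainder, with its arguments in increasing order. The number of colours is bounded in terms of $p$, $\Sigma$ and $K$. By Ramsey's theorem, there is a subset $I_s$, of any prescribed size if $I_{s+1}$ is large enough, all of whose $s$-element subsets have the same colour $c_s$. Subdivide the subcube by fixing the letters in $I_{s+1}\setminus I_s$. The $s$-element sets $S\subset I_s$ contribute the term of index $s$ in \eqref{eq:homogeneous}. Every other $c_S$ now depends on fewer than $s$ free letters. Expanding it again into normalised functions preserves its divisibility by $\varpi^{|S|}$, so the new remainder is filtered. This completes the step, and we end with $I\coloneqq I_1$.
\end{proof}

\subsection*{Weakly interacting switches}

\begin{lemma}\label{lem:Boolean}
Let $d\ge2$ and $\kappa\ge1$, put $K\coloneqq d+\kappa(p-1)$, and let $R_1$ be sufficiently large in terms of $p$, $d$ and $\kappa$. Suppose that $G\colon\{0,1\}^{R_1}\to\CO/\varpi^K$ satisfies the following, at all points of the cube:
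\begin{enumerate}
\item every difference of $G$ in $t$ distinct coordinates is divisible by $\varpi^{dt}$, for all $t\ge1$;
\item no difference of $G$ in one coordinate is divisible by $\varpi^{d+1}$.
\end{enumerate}
Then $\PP(G=0)\le2p^{-\kappa}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:Ramsey} with $\Sigma=\{0,1\}$ and with $r$ large in terms of $p^\kappa$. The term of index $s$ in \eqref{eq:homogeneous} is now a constant times $\binom{y}{s}$, where $y$ is the number of ones in $I_s$. Since $I\subset I_s$, on each subcube we have $G=g(X)$, where $X\in\{0,\dots,r\}$ is the number of ones among the free letters.

The finite differences $\Delta^tg$ of $g$ are $t$-fold differences of $G$. For $0<h<p^\kappa$ and $0\le X\le r-h$, write
\[
g(X+h)-g(X)=\sum_{t=1}^h\binom ht\Delta^tg(X).
\]
The term $t=1$ has valuation $v(h)+d<K$. For $t\ge2$, we use $\binom ht=\frac ht\binom{h-1}{t-1}$ and $v(t)\le t-1$; the latter holds since $v(p^i)=i(p-1)\le p^i-1$. Thus the term of index $t$ vanishes or has valuation at least
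\[
v(h)-(t-1)+dt=v(h)+d+(d-1)(t-1)>v(h)+d.
\]
Hence $g(X+h)\ne g(X)$, and the zeros of $g$ are at least $p^\kappa$ apart. The binomial distribution is unimodal, so such a set has probability at most $p^{-\kappa}+2\max_j\PP(X=j)$. This is at most $2p^{-\kappa}$ for large $r$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:LO}}
Choose $\kappa\ge1$ with $4p^{-\kappa}\le\delta$, and let $K$ and $R_1$ be as in Lemma~\ref{lem:Boolean}. We shall choose integers $\ell$, $R_2$ and $R$ in this order, each large in terms of $p$, $d$, $\delta$ and the preceding ones. We then take $\beta\coloneqq p^{-R^d}$. Let $\Phi$ be the $d$-th symbol of $F$.

\medskip\noindent\emph{Step 1: reduction to words.}
Choose vectors $w_{i,j}\in V$ satisfying \eqref{eq:pattern}, and put $w_{0,j}\coloneqq0$ and $\Sigma\coloneqq\{0,1,\dots,d\}$. For $f\in V$ and $x\in\Sigma^R$, set
\[
G(x)\coloneqq F\Big(f+\sum_{j=1}^Rw_{x_j,j}\Big)\bmod\varpi^K.
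\]
For each $x$, the argument of $F$ is uniform in $V$ if $f$ is. So it suffices to prove that $\PP_x(G(x)=0)\le\delta$ for every fixed $f$.

The function $G$ is filtered, because $F$ is admissible. By Lemma~\ref{lem:Ramsey} with $r=d\ell R_2$, we may restrict to a subcube on which \eqref{eq:homogeneous} holds. Partition $[R]$ into $R_2$ intervals, called \emph{blocks}, each containing $d\ell$ free positions. A \emph{filling} of a block is a choice of its free letters.

\medskip\noindent\emph{Step 2: types.}
Fix a block $B$. For $1\le s<K$ and a word $y$ of length between $1$ and $d-1$, count the occurrences of $y$ as a subsequence, not necessarily contiguous, of $x|_{B\cap I_s}$. The list of all these counts modulo $p^K$ is the \emph{type} of the filling. Types lie in a finite abelian group $\Gamma$ that depends only on $p$, $d$ and $K$.

Split the term of index $s$ in \eqref{eq:homogeneous} according to the number of the indices $j_1,\dots,j_s$ that lie in each block. Consider a part with exactly $l$ indices in $B$. Since $B$ is an interval, this part is a linear combination of the subsequence counts of length $l$ in $B\cap I_s$, with coefficients that do not depend on the filling of $B$. Therefore:
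\begin{equation}\label{eq:type}
\text{if $l<d$, then the part depends on the filling of $B$ only through its type.}
\end{equation}
Let $H_B\in\F_p$ be the part with $s=l=d$, divided by $\varpi^d$ and reduced modulo $\varpi$. It is a function of the filling of $B$ alone.

\medskip\noindent\emph{Step 3: one switch in each block.}
We claim that, for large $\ell$, the block $B$ has two fillings of the same type with different values of $H_B$.

Let $k_1<\dots<k_{d\ell}$ be the free positions of $B$. For $i\in[d]$, the $i$-th \emph{class} consists of the $k_a$ with $a\equiv i\bmod d$. Fill $B$ at random, giving each position of the $i$-th class the letter $0$ or $i$ independently and with equal probability. Let $X_i$ denote the letters in the $i$-th class.

If the claim fails, then $\psi(H_B)$ is a function of the type $\tau$. Expanding this function in characters of $\Gamma$, we find a character $\chi$ with
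\[
\big|\EE\,\psi(H_B)\overline{\chi(\tau)}\big|\ge1/\#\Gamma.
\]
Each subsequence count is a sum of terms that involve fewer than $d$ positions, and so each term misses some class. Hence $\chi(\tau)$ is a product of $d$ functions of modulus $1$, the $i$-th of which does not depend on $X_i$. Applying Cauchy--Schwarz once for each class, as in \cite{BNS}, removes these functions and gives
\begin{equation}\label{eq:box}
(\#\Gamma)^{-2^d}\le\EE\,\psi\Big(\sum_{\omega\in\{0,1\}^d}(-1)^{d-|\omega|}H_B\big(X_1^{\omega_1},\dots,X_d^{\omega_d}\big)\Big),
\end{equation}
where $X_i^0$ and $X_i^1$ are independent copies of $X_i$.

Now form the same alternating sum with $G$ in place of $H_B$, keeping the letters outside $B$ fixed. A summand of \eqref{eq:homogeneous} cancels unless its indices meet all $d$ classes, and the summands with $s>d$ are divisible by $\varpi^{d+1}$. So the alternating sum in \eqref{eq:box} is that of $G$, divided by $\varpi^d$ and reduced modulo $\varpi$. By the definition of the symbol and by \eqref{eq:pattern}, it equals
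\[
\Phi\Big(\sum_{a\equiv1}z_aw_{1,k_a},\dots,\sum_{a\equiv d}z_aw_{d,k_a}\Big)=\sum_{\substack{a_1<\dots<a_d\\a_i\equiv i\bmod d}}z_{a_1}\cdots z_{a_d},
\]
where the $z_a$ are independent, each being the difference of two fair bits.

Let $E_i$ be the $(d+1)\times(d+1)$ matrix with a single entry $1$ in position $(i,i+1)$. The last sum is the upper right entry of the ordered product
\[
\prod_{b=0}^{\ell-1}(1+z_{bd+1}E_1)\cdots(1+z_{bd+d}E_d).
\]
This is a random walk of length $\ell$ on the group of upper unitriangular matrices over $\F_p$. The support of its steps contains the identity and the generators $1+E_i$, so it converges to the uniform distribution. Thus the right-hand side of \eqref{eq:box} tends to $0$ as $\ell\to\infty$. As $\Gamma$ does not depend on $\ell$, this proves the claim.

\medskip\noindent\emph{Step 4: conclusion.}
Fix such a pair of fillings in every block, and return to the uniform distribution on the subcube. Call a block \emph{active} if its filling belongs to its pair. The blocks are active independently, each with probability $2(d+1)^{-d\ell}$. For large $R_2$, at least $R_1$ blocks are active with probability at least $1-\delta/2$.

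Condition on a set of at least $R_1$ active blocks, and on the fillings of all blocks other than the first $R_1$ active ones. Then $G$ becomes a function of $R_1$ independent fair bits. Take a difference in $t$ of these bits. By \eqref{eq:type}, a part of \eqref{eq:homogeneous} cancels unless it has at least $d$ indices in each of the $t$ blocks. The surviving parts have $s\ge dt$, so the difference is divisible by $\varpi^{dt}$. For $t=1$, the difference is congruent modulo $\varpi^{d+1}$ to $\varpi^d$ times the change in $H_B$, which is nonzero. So Lemma~\ref{lem:Boolean} applies, and the conditional probability that $G=0$ is at most $2p^{-\kappa}\le\delta/2$. Altogether $\PP_x(G(x)=0)\le\delta$. \qed

\section{The Cartier operator and the term of order \texorpdfstring{$p$}{p}}\label{sec:Cartier}

This section contains the proof of Proposition~\ref{prop:bias}. It is convenient to work with the $\F_q$-valued analogue of \eqref{eq:Theta},
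\[
\widetilde\Theta_Q(f_1,\dots,f_p)\coloneqq\sum_{j\ge0}\Big(\sum_{\deg m\le j}\ \prod_{i=1}^pf_i[m]\Big).
\]
Let $(e_l)$ and $(e_l^*)$ be bases of $\F_q$ over $\F_p$ that are dual for the trace. Then $f[m]=\sum_le_l^*\langle e_lf,m\rangle$. Hence the outer sum above is finite, and $\Tr_{\F_q/\F_p}\widetilde\Theta_Q$ is an $\F_p$-linear combination of the $k^p$ forms $\Theta_Q(e_{l_1}f_1,\dots,e_{l_p}f_p)$. Each of these has the same bias as $\Theta_Q$, so Lemma~\ref{lem:bias}(c) gives
\begin{equation}\label{eq:compare}
\bias(\Theta_Q)^{k^p}\le\bias\big(\Tr_{\F_q/\F_p}\widetilde\Theta_Q\big).
\end{equation}

\subsection*{A trace formula}
Recall that the Cartier operator $C$ on rational differentials is additive, kills exact forms, fixes logarithmic forms, and satisfies
\[
C(g^p\omega)=g\,C(\omega),\qquad(\Res_\alpha C\omega)^p=\Res_\alpha\omega.
\]
Put $\CC\coloneqq C^k$. This operator is $\F_q$-linear. It sends $x^i\,dx/x$ to $x^{i/q}\,dx/x$ if $q\mid i$, and to $0$ otherwise. Let
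\[
\Omega\coloneqq\big\{h\,dx/Q^{p+1}:h\in\F_q[x],\ \deg h\le(p+1)n-2\big\}.
\]
These are the differentials over $\F_q$ with poles of order at most $p+1$ at the roots of $Q$ and no other poles. Let $A\coloneqq\F_q[\epsilon_1,\dots,\epsilon_p]/(\epsilon_1^2,\dots,\epsilon_p^2)$, and extend $\CC$ by $A$-linearity.

The next lemma is a case of the trace formulas of Dwork \cite{Dwork} and Anderson \cite{Anderson}. As our coefficient ring is not reduced, we give the proof.

\begin{lemma}\label{lem:trace}
Let $f_1,\dots,f_p\in V_Q$ and $\rho\coloneqq\prod_i(1+\epsilon_if_i)$. The operator $\CC_\rho\colon\omega\mapsto\CC(\rho\omega)$ preserves $A\otimes\Omega$, and
\[
\sum_m\prod_{i=1}^p\big(1+\epsilon_if_i[m]\big)T^{\deg m}=(1-T)\det\big(1-T\CC_\rho\mid A\otimes\Omega\big).
\]
\end{lemma}

\begin{proof}
Put $N\coloneqq(p+1)n$ and $r\coloneqq\rho\,Q^{(p+1)(q-1)}$. Then $r\in A[x]$ is monic of degree $(q-1)N$ and divisible by $Q$. For $m$ coprime to $Q$, the product of the values of $Q$ at the roots of $m$ lies in $\F_q^\times$. Therefore $\prod_{m(\alpha)=0}r(\alpha)=\prod_i(1+\epsilon_if_i[m])$, and the left-hand side in the lemma equals
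\begin{equation}\label{eq:Euler}
\prod_P\Big(1-T^{\deg P}\prod_{P(\alpha)=0}r(\alpha)\Big)^{-1},
\end{equation}
the product being over all monic irreducible $P\in\F_q[x]$.

Lift $r$ to a monic polynomial $\hat r$ over the torsion-free ring $\hat A\coloneqq\Z_q[\epsilon_1,\dots,\epsilon_p]/(\epsilon_1^2,\dots,\epsilon_p^2)$, where $\Z_q$ is the ring of Witt vectors of $\F_q$. Let $\mathsf U$ be the linear map sending $x^i$ to $x^{i/q}$ if $q\mid i$, and to $0$ otherwise. Then $\mathsf B\colon h\mapsto\mathsf U(\hat rh)$ acts on the polynomials over $\hat A$ of degree at most $N$. We have $\mathsf B^jh=\mathsf U^j(\hat r_jh)$, where $\hat r_j(x)\coloneqq\hat r(x)\hat r(x^q)\cdots\hat r(x^{q^{j-1}})$. So $\tr\mathsf B^j$ is the sum of the coefficients of $\hat r_j$ with index divisible by $q^j-1$, that is,
\[
(q^j-1)\tr\mathsf B^j=\sum_{z^{q^j-1}=1}\hat r_j(z).
\]
Multiplying by $T^j/j$, summing over $j$ and exponentiating, we get
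\[
\frac{\det(1-T\mathsf B)}{\det(1-qT\mathsf B)}=\prod_o\Big(1-T^{\#o}\prod_{z\in o}\hat r(z)\Big)^{-1},
\]
where $o$ runs over the orbits of $z\mapsto z^q$ on the roots of unity of order prime to $p$. Reducing modulo $p$, we see that $\det(1-T\mathsf B)$ becomes the product \eqref{eq:Euler} without the factor at $P=x$.

The span of $x,\dots,x^{N-1}$ is stable under $\mathsf B$. The quotient by this span has basis $1,x^N$, and it contributes $(1-r(0)T)(1-T)$ to the determinant modulo $p$. Finally, the map $xh\mapsto h\,dx/Q^{p+1}$ identifies the reduction of the span with $A\otimes\Omega$. It carries $\mathsf B$ to $\CC_\rho$, because $\CC(rh\,dx)=Q^{p+1}\CC(\rho h\,dx/Q^{p+1})$.
\end{proof}

\subsection*{Restriction to \texorpdfstring{$p$}{p}-th powers}
For $g\in\F_q[x]$, define
\[
\phi_Q(g)\coloneqq\Tr_{\F_{q^n}/\F_q}\Big(\frac{g(\xi)\,\nu}{Q'(\xi)}\Big).
\]

\begin{lemma}\label{lem:symbol}
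There is $\gamma\in\F_q^\times$ such that, for all $g_1,\dots,g_p\in\F_q[x]$ of degree less than $n/p$,
\[
\widetilde\Theta_Q\big(g_1^p/Q,\dots,g_p^p/Q\big)=\gamma\,\phi_Q(g_1\cdots g_p)^p.
\]
\end{lemma}

\begin{proof}
We first describe $1-\CC$ on $\Omega$. Since $p\mid n$, the form $\omega_0\coloneqq dQ/Q$ lies in $\Omega$. The operator $\CC$ lowers the order of every multiple pole. So a form that it fixes has simple poles, and its residues lie in $\F_q$. Thus the kernel of $1-\CC$ is $\F_q\omega_0$, and its image is a hyperplane.

To identify this hyperplane, put
\[
\phi(\omega)\coloneqq\sum_{j\in\Z/n\Z}j\Res_{\xi_j}\omega,
\]
which makes sense as $p\mid n$. The residues of $\omega\in\Omega$ are conjugate over $\F_q$ and sum to zero. Hence a shift of the index $j$ does not change $\phi(\omega)$. This shows that $\phi(\omega)\in\F_q$ and that $\phi(\CC\omega)=\phi(\omega)$. Every element of $\F_{q^n}$ of trace zero is the residue at $\xi$ of a form in $\Omega$. By the linear independence of field automorphisms, $a\mapsto\sum_jja^{q^j}$ is not a multiple of the trace, so $\phi\ne0$. Therefore the image of $1-\CC$ is $\ker\phi$.

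Now take $f_i=g_i^p/Q$, and put $g\coloneqq g_1\cdots g_p$ and $\epsilon\coloneqq\epsilon_1\cdots\epsilon_p$. By Lemma~\ref{lem:trace}, the value that we want is the coefficient of $\epsilon$ in $\det(1-\CC_\rho)$. Any form $h^p\,dQ/Q^{j+1}$ with $0<j<p$ is exact. Expanding $\rho$, we deduce that
\[
(1-\CC_\rho)\omega_0=-\epsilon\,\omega_1,\qquad\omega_1\coloneqq\CC\big(g^p\,dQ/Q^{p+1}\big).
\]
Compute the determinant in a basis of $\Omega$ that begins with $\omega_0$. The first column is divisible by $\epsilon$, so we may set all the $\epsilon_i$ equal to $0$ in the other columns. These columns then form a basis of $\ker\phi$. It follows that $\det(1-\CC_\rho)=\gamma\,\phi(\omega_1)\,\epsilon$ for some $\gamma\in\F_q^\times$ that does not depend on the $g_i$.

Since $\phi\circ\CC=\phi$ and $C(g^p\,dQ/Q^{p+1})=g\,dQ/Q^2$, we have $\phi(\omega_1)=\phi(g\,dQ/Q^2)^p$. Write $g/Q=\sum_ja_j/(x-\xi_j)$ with $a_j=g(\xi_j)/Q'(\xi_j)$, and $Q'/Q=\sum_l1/(x-\xi_l)$. Then
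\[
\phi\Big(\frac{g\,dQ}{Q^2}\Big)=\sum_{j\ne l}j\,\frac{a_j+a_l}{\xi_j-\xi_l}=\sum_ja_j\sum_{l\ne j}\frac{l-j}{\xi_l-\xi_j}=\sum_j(a_0\nu)^{q^j}=\phi_Q(g).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bias}]
Let $n$ be large and $\mu\coloneqq\lfloor n/(16p^4)\rfloor$. By \eqref{eq:compare}, it suffices to show that $Q$ is degenerate whenever
\begin{equation}\label{eq:large-bias}
\bias\big(\Tr_{\F_q/\F_p}\widetilde\Theta_Q\big)>pq^{-\mu}.
\end{equation}
Put $s_{\max}\coloneqq(p-1)(n/p-\mu)$. Given an integer $s\in[0,s_{\max}]$, write $s=s_1+\dots+s_{p-1}$ with $0\le s_i\le n/p-\mu$. Restrict the form to the arguments $f_i=g_i^p/Q$, where $g_i=x^{s_i}h_i$ with $\deg h_i<\mu$ for $i<p$, and where $\deg g_p<n/p$. These range over $\F_p$-subspaces of $V_Q$.

By \eqref{eq:large-bias}, Lemma~\ref{lem:bias}(b), \eqref{eq:bias} and Lemma~\ref{lem:symbol}, the functional $g_p\mapsto\phi_Q(x^sh_1\cdots h_{p-1}g_p)$ vanishes for a proportion greater than $pq^{-\mu}$ of the tuples $(h_i)$. The proportion of tuples with $h_1\cdots h_{p-1}=0$ is smaller than this. Hence there is a nonzero polynomial $w_s$ of degree less than $p\mu$ such that
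\[
\phi_Q(w_sx^i)=0\qquad\text{for }s\le i<s+n/p.
\]

Choose at most $3p$ values of $s$, including $0$ and $s_{\max}$, with consecutive gaps at most $n/(2p)$. Let $w$ be the product of the corresponding $w_s$, so that $\deg w<3p^2\mu$. For each chosen $s$, we have $\phi_Q(wx^i)=0$ when $s\le i<s+n/p-3p^2\mu$. Since $3p^2\mu\le n/(2p)$, these ranges cover $0\le i<n-4p^2\mu$.

Write $w(\xi)\nu=c(\xi)$ with $c\in\F_q[x]$ and $\deg c<n$. By Euler's formula, the trace of $\xi^i/Q'(\xi)$ is $0$ for $0\le i\le n-2$ and $1$ for $i=n-1$. So if $c\ne0$, then $\phi_Q(wx^{n-1-\deg c})$ is the leading coefficient of $c$. This forces $\deg c<4p^2\mu$. As $4p^2\mu\le n/(4p^2)$, the polynomial $Q$ is degenerate.
\end{proof}

\section{Degenerate denominators}\label{sec:degenerate}

It remains to prove Proposition~\ref{prop:degenerate}. We use Poonen's device \cite{Poonen} of decoupling a polynomial from its derivative in characteristic $p$.

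\begin{proof}[Proof of Proposition~\ref{prop:degenerate}]
There are $O(q^{n/(2p^2)})$ pairs $(c,w)$ as in Definition~\ref{def:degenerate}. So it suffices to fix one pair, and to show that $O(q^{n-n/p^2})$ polynomials $Q$ satisfy $\nu=c(\xi)/w(\xi)$.

Put $N\coloneqq n/p$, and let $\sigma$ act on $\F_{q^p}[x]$ by raising the coefficients to the power $q$. Let $G$ be the minimal polynomial of $\xi$ over $\F_{q^p}$. It has degree $N$, and $Q=\prod_{i=0}^{p-1}\sigma^iG$, so it is enough to count the possibilities for $G$. For $0<i<p$, set $E_i\coloneqq\sigma^iG-G$, and note that $E_i(\xi)=(\sigma^iG)(\xi)\ne0$. Grouping the terms of $\nu$ by the class of $j$ modulo $p$ gives $\nu=-\sum_ii\,(\sigma^iG)'(\xi)/E_i(\xi)$. Hence $\xi$ is a zero of the rational function
\[
R_G\coloneqq G'S+\sum_{i=1}^{p-1}\frac{iE_i'}{E_i}+\frac cw,\qquad S\coloneqq\sum_{i=1}^{p-1}\frac i{E_i}.
\]

Partition the $q^n$ monic polynomials $G\in\F_{q^p}[x]$ of degree $N$ into classes, two polynomials being equivalent if their difference lies in $\F_q[x]$. There are $q^{n-N}$ classes, and the $E_i$ are constant on each. We may ignore the classes in which some $E_i$ is zero.

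We first show that few $G$ have $S=0$. Write $G=x^N+\sum_{l=1}^p\gamma_lG_l$, where $(\gamma_l)$ is a basis of $\F_{q^p}$ over $\F_q$ and the $G_l\in\F_q[x]$ have degree less than $N$. Fix $\theta$ of degree $N$ over $\F_q$. For uniform $G$, the values $G_l(\theta)$ are independent and uniform in $\F_{q^N}$. The matrix $(\sigma^i\gamma_l)_{0\le i<p,\,1\le l\le p}$ is invertible, so the $E_i(\theta)$ are linearly independent linear forms in these values. Consequently $\sum_ii\prod_{j\ne i}E_j(\theta)$ is a nonzero polynomial of degree $p-2$ in them. It vanishes if $S=0$. By the Schwartz--Zippel lemma, this happens for at most $pq^{n-N}$ polynomials $G$.

Now consider a class with $S\ne0$. On this class $G'$ takes $q^{N-N/p}$ values, each for $q^{N/p}$ polynomials $G$, and $R_G$ depends only on $G'$. At most one value of $G'$ gives $R_G=0$. For each of the other values, $wE_1\cdots E_{p-1}R_G$ is a fixed nonzero polynomial of degree less than $pN$. The polynomials $G$ that we are counting are monic irreducible factors of it of degree $N$, so there are fewer than $p$ of them. Thus the class contributes at most $q^{N/p}+pq^{N-N/p}$ possibilities.

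In total, the number of possible $G$ is at most
\[
pq^{n-N}+q^{n-N}\big(q^{N/p}+pq^{N-N/p}\big)\ll q^{n-N/p}=q^{n-n/p^2}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} N.~Alon and R.~Beigel, \emph{Lower bounds for approximations by low degree polynomials over $\Z_m$}, Proc. 16th IEEE Conference on Computational Complexity (2001), 184--187.

\bibitem{Anderson} G.~W. Anderson, \emph{An elementary approach to $L$-functions mod $p$}, J. Number Theory \textbf{80} (2000), 291--303.

\bibitem{BNS} L.~Babai, N.~Nisan and M.~Szegedy, \emph{Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs}, J. Comput. System Sci. \textbf{45} (1992), 204--232.

\bibitem{BHKP} L.~Bary-Soroker, D.~Hokken, G.~Kozma and B.~Poonen, \emph{Irreducibility of Littlewood polynomials of special degrees}, arXiv preprint (2023).

\bibitem{Bombieri} E.~Bombieri, \emph{On exponential sums in finite fields}, Amer. J. Math. \textbf{88} (1966), 71--105.

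\bibitem{BDFL} A.~Bucur, C.~David, B.~Feigon and M.~Lal\'in, \emph{Statistics for ordinary Artin--Schreier covers and other $p$-rank strata}, Trans. Amer. Math. Soc. \textbf{368} (2016), 2371--2413.

\bibitem{CO} C.-L. Chai and F.~Oort, \emph{A note on the existence of absolutely simple Jacobians}, J. Pure Appl. Algebra \textbf{155} (2001), 115--120.

\bibitem{Chavdarov} N.~Chavdarov, \emph{The generic irreducibility of the numerator of the zeta function in a family of curves with large monodromy}, Duke Math. J. \textbf{87} (1997), 151--180.

\bibitem{Chowla} \emph{Chowla's nonvanishing conjecture over global function fields of odd characteristic}, preprint (2026), arXiv:2612.34089.

\bibitem{CDFKSW} E.~Costa, R.~Donepudi, R.~Fernando, V.~Karemaker, C.~Springer and M.~West, \emph{Restrictions on Weil polynomials of Jacobians of hyperelliptic curves}, Arithmetic geometry, number theory, and computation, Springer, 2021, 259--276.

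\bibitem{Dwork} B.~Dwork, \emph{On the rationality of the zeta function of an algebraic variety}, Amer. J. Math. \textbf{82} (1960), 631--648.

\bibitem{EHR} N.~D. Elkies, E.~W. Howe and C.~Ritzenthaler, \emph{Genus bounds for curves with fixed Frobenius eigenvalues}, Proc. Amer. Math. Soc. \textbf{142} (2014), 71--84.

\bibitem{ELS} J.~S. Ellenberg, W.~Li and M.~Shusterman, \emph{Nonvanishing of hyperelliptic zeta functions over finite fields}, Algebra Number Theory \textbf{14} (2020), 1895--1909.

\bibitem{EP} A.~Entin and N.~Pirani, \emph{Local statistics for zeros of Artin--Schreier $L$-functions}, Trans. Amer. Math. Soc. \textbf{376} (2023).

\bibitem{HZ} E.~W. Howe and H.~J. Zhu, \emph{On the existence of absolutely simple abelian varieties of a given dimension over an arbitrary field}, J. Number Theory \textbf{92} (2002), 139--163.

\bibitem{Kowalski} E.~Kowalski, \emph{The large sieve, monodromy and zeta functions of curves}, J. Reine Angew. Math. \textbf{601} (2006), 29--69.

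\bibitem{KPS} P.~Koymans, C.~Pagano and M.~Shusterman, \emph{Chowla's non-vanishing conjecture over $\F_q(T)$}, preprint (2026), arXiv:2609.11855.

\bibitem{Li} W.~Li, \emph{Vanishing of hyperelliptic $L$-functions at the central point}, J. Number Theory \textbf{191} (2018), 85--103.

\bibitem{Lovett} S.~Lovett, \emph{The analytic rank of tensors and its applications}, Discrete Anal. (2019), Paper No.~7.

\bibitem{Poonen} B.~Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. (2) \textbf{160} (2004), 1099--1127.

\bibitem{Smith} A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I}, arXiv:2207.05674.

\end{thebibliography}

\end{document}
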